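# Self-similar core collapse in the orbit-averaged Fokker–Planck equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hénon's orbit-averaged Fokker–Planck equation for spherical star clusters has smooth self-similar solutions whose central density blows up in finite time. Such solutions describe the gravothermal catastrophe and have been known only from computations. We construct infinitely many, each leaving behind an exact cusp $r^{-\alpha_n}$. The exponents $\alpha_n$ converge to $2$ from alternating sides with asymptotic ratio $-e^{-\pi/\sqrt7}$, so the classical eigenvalue problem does not determine the exponent. The proof inserts an artificial heat source in the core, builds a curve of solutions of the modified problem, and shows that the source changes sign infinitely often along this curve.

## 1 Introduction

### 1.1 Main result

We study the collisional evolution of a spherical, isotropic cluster of identical stars. Its distribution function $f(t,E)$ depends on the orbital energy $E$ and obeys the orbit-averaged Fokker–Planck, or Landau, equation [11]

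$$
\partial_Eh\,\partial_tf-\partial_th\,\partial_Ef=\partial_E\big(D\,\partial_Ef+Mf\big). \tag{1.1}
$$

The gravitational potential $\phi(t,r)$ is radial on $\mathbb R^3$. We normalise it by $\phi(t,0)=0$, so that $0\le E<E_\infty:=\phi(t,\infty)\le\infty$. In suitable units,

$$
\begin{gathered}
\Delta\phi=\rho:=\int_\phi^{E_\infty}f(E)\,(E-\phi)^{1/2}\,dE,\qquad
h(E):=\int_0^\infty(E-\phi)_+^{3/2}\,r^2\,dr,\\
M(E):=\int_0^Ef\,dh,\qquad I(E):=\int_E^{E_\infty}f\,dE',\qquad D(E):=\int_0^EI\,dh .
\end{gathered} \tag{1.2}
$$

Here $\rho$ is the density, while $h$ and $M$ are proportional to the phase volume and the mass below energy $E$.

A *self-similar collapse* with rate $c>0$ and exponent $\alpha\in(0,3)$ is a solution of the form

$$
f(t,E)=\tau^{-1}f(R^{\alpha-2}E),\qquad \phi(t,r)=R^{2-\alpha}\phi(r/R), \tag{1.3}
$$

where

$$
\tau:=1-c(1-\nu)t,\qquad R:=\tau^{2/(6-\alpha)},\qquad \nu:=\frac{2(3-\alpha)}{3(4-\alpha)}. \tag{1.4}
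$$

This scaling respects (1.2), and multiplies $\rho$ by $R^{-\alpha}$ and $h$ by $\tau^{1/(1-\nu)}$. Equation (1.1) says that the time derivative of $f$ at fixed $h$ equals $\partial_h(Df_E+Mf)$. Hence (1.3) solves (1.1) provided that the profile satisfies (1.2) and

$$
Df_E+Mf=c\,(hf-\nu M). \tag{1.5}
$$

This is the nonlinear eigenvalue problem of Heggie and Stevenson [10]; see also [13, (1.7)–(1.9)]. Both $c$ and $\alpha$ are unknown. We show that

1. the problem has smooth solutions, and
2. it has infinitely many eigenvalues.

**Theorem 1.1 (Existence).** *There are $n_0\in\mathbb N$ and $C_1,C_2>0$ such that (1.2), (1.5) has solutions $(f_n,\phi_n,c_n,\alpha_n)$, $n\ge n_0$, with*

$$
c_n\sim C_1e^{-4\pi n/\sqrt7}\qquad\text{and}\qquad \alpha_n-2\sim C_2(-1)^ne^{-\pi n/\sqrt7}\qquad\text{as }n\to\infty .
$$

*The function $f_n$ is smooth on $[0,E_\infty)$, decreases strictly to zero, and satisfies $f_n(0)=-\partial_Ef_n(0)=1$. The potential $\phi_n$ is smooth on $\mathbb R^3$, and $\rho_n(r)\sim K_nr^{-\alpha_n}$ as $r\to\infty$ for some $K_n>0$.*

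*The corresponding solution (1.3) of (1.1) is smooth for $t<t_n:=1/(c_n(1-\nu_n))$. Its density satisfies*

$$
\rho(t,0)=\rho_n(0)\,(1-t/t_n)^{-2\alpha_n/(6-\alpha_n)}\qquad\text{and}\qquad \lim_{t\nearrow t_n}\rho(t,r)=K_nr^{-\alpha_n}\quad\text{for }r>0 .
$$

**Remark 1.2.** For large even $n$ we have $2<\alpha_n<\frac52$. Then $E_\infty$ is finite and $f_n$ is asymptotic to a multiple of $(E_\infty-E)^{(6-\alpha_n)/(2\alpha_n-4)}$, which is the boundary condition used in [10, 13]. For large odd $n$ the potential is unbounded, and the core cools while it collapses.

Throughout, $\sim$ means that the quotient tends to $1$. The letter $C$ denotes a positive constant that may change from line to line.

### 1.2 Background

Antonov [1] and Lynden-Bell and Wood [18] discovered that a sufficiently concentrated self-gravitating system is thermally unstable. Lynden-Bell and Eggleton [17] proposed that the resulting collapse is self-similar. Modelling the cluster as a conducting gas, they argued on physical grounds that $2<\alpha<\frac52$, and computed $\alpha\approx2.21$.

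For the kinetic equation (1.1), Cohn [6] observed self-similar collapse with $\alpha\approx2.23$ in time-dependent simulations. Heggie and Stevenson [10] then solved (1.5) numerically on a truncated energy interval. Ito [13] obtained $\alpha\approx2.2305$ on the whole interval by a spectral method, and describes the considerable numerical difficulties involved. Whether scale invariance fixes $\alpha$ is discussed in [16, 3]. We know of no earlier proof that (1.5) has a solution with $c>0$ and a power-law halo.

Among rigorous results for related equations, Guillen and Silvestre [9] showed that the spatially homogeneous Landau equation does not blow up. Singularities have been obtained for the inhomogeneous equation with very hard potentials [4], and for a gravitational system with a modified collision operator [14].

The closest work in method is Sandine's construction [20] of Hunter's imploding solutions [12] of the isothermal Euler–Poisson system; see also [7] for the semilinear heat equation. We borrow from these works the idea that the oscillation of a regular steady state about a singular one selects a sequence of self-similar profiles.

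### 1.3 Contributions

The profiles in [7, 20] solve ordinary differential equations, so two local solutions can be matched at a point. In (1.5), every energy is coupled to all lower and all higher energies. Our proof therefore rests on different ingredients.

1. We add a heat source to the core and solve the modified equation on the whole energy interval, for every small $c$.
2. We use an unknown that measures the logarithmic temperature gradient. Halos with different exponents are then close in the supremum norm, and no weights are needed.
3. We solve the linear problem governing the transition from core to halo in terms of gamma functions. This gives both the invertibility of the linearisation and the sign changes of the source. Reducing a linear kinetic equation to a difference equation, which is then solved by a Cauchy integral, is a technique known from wave turbulence [2, 8].

Like the computed profile, ours have infinite total mass. We do not prove that the profile with $\alpha\approx2.23$ belongs to our sequence, and we do not address stability.

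### 1.4 Outline of the analysis

Take $\xi:=-\log f\in[0,\infty)$ as independent variable, and let primes denote $\xi$-derivatives. After division by $Mf$, equation (1.5) reads

$$
\mathcal A=ce^{\xi}(\mathcal U-\nu),\qquad\text{where}\qquad \mathcal A:=1+\frac{Df_E}{Mf}\quad\text{and}\quad\mathcal U:=\frac{hf}{M}. \tag{1.6}
$$

The isothermal sphere has $\mathcal A=0$, and its $\mathcal U$ oscillates about $\frac13$ with amplitude of order $e^{-\xi/4}$. The two sides of (1.6) compete near $\xi=\log(1/c)$, where this amplitude is of order $c^{1/4}$. The phase of the oscillation at that point decides whether the core must be heated or cooled.

In Section 2 we realise $\mathcal A$ and $\mathcal U$ as smooth maps on a Banach space. Section 3 treats their linearisations. In Section 4 we construct the curve of heated solutions and prove Theorem 1.1.

## 2 The isothermal sphere and functional-analytic setting

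Let $X:=C([0,\infty])$ be the space of continuous real functions with a finite limit at infinity, with the supremum norm $\|\cdot\|$. Let $X_0$ be the subspace on which the limit is zero. We also put

$$
q_0:=\Gamma(\tfrac32),\qquad Q(s):=4s^2+2s+2=4(s-s_0)(s-\bar s_0),\qquad s_0:=\frac{-1+i\sqrt7}{4}.
$$

### 2.1 The isothermal sphere

For $f=e^{-E}$ we have $\xi=E$, and the potential is the regular solution of $\Delta\phi_0=q_0e^{-\phi_0}$ with $\phi_0(0)=0$. Let $r_0(\xi)$ be the inverse function of $\phi_0$. Integration by parts gives

$$
h_0(\xi)=\tfrac12\int_0^\xi r_0(\sigma)^3(\xi-\sigma)^{1/2}\,d\sigma,\qquad
g_0(\xi):=h_0'(\xi)=\tfrac14\int_0^\xi r_0(\sigma)^3(\xi-\sigma)^{-1/2}\,d\sigma . \tag{2.1}
$$

We write $M_0$ and $\mathcal U_0$ for the corresponding $M$ and $\mathcal U$. For any cluster, $M'=e^{-\xi}h'$ implies

$$
N:=M-hf=\int_0^\xi he^{-\sigma}\,d\sigma\qquad\text{and}\qquad \mathcal U'=\mathcal U\Big(\frac{h'N}{hM}-1\Big). \tag{2.2}
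$$

The following lemma builds on the classical phase-plane analysis of the isothermal sphere [5, Chapter IV].

**Lemma 2.1.** *The functions $x_0:=r_0\,\partial_r\phi_0(r_0)$ and $y_0:=q_0r_0^2e^{-\xi}$ satisfy $x_0\sim2\xi$ and $y_0\sim6\xi$ as $\xi\to0$, and both tend to $2$ as $\xi\to\infty$. The function $\varkappa:=g_0N_0/(h_0M_0)$ belongs to $X$. There is $\zeta_0\in\mathbb C\setminus\{0\}$ such that*

$$
\mathcal U_0=\tfrac13+\operatorname{Re}(\zeta_0e^{s_0\xi})+O(e^{-\xi/3})\qquad\text{and}\qquad \mathcal U_0'=O(e^{-\xi/4}). \tag{2.3}
$$

*Proof.* Near the origin, $\phi_0\sim q_0r^2/6$ and $\partial_r\phi_0\sim q_0r/3$. This gives the behaviour of $x_0$ and $y_0$ at $\xi=0$. It also gives $h_0\sim C\xi^3$ and $\varkappa(0)=\frac34$.

As functions of $\log r$, the pair $(x_0,y_0)$ solves $\dot x=y-x$, $\dot y=y(2-x)$. Along solutions, $\frac12(x-2)^2+y-2\log y$ has derivative $-(x-2)^2$. Hence $(x_0,y_0)\to(2,2)$ by LaSalle's principle.

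In the variable $\xi$ the system is $x'=y/x-1$, $y'=y(2/x-1)$, and $(2,2)$ is a focus with eigenvalues $s_0,\bar s_0$. Since the orbit is not constant, $r_0^3$ has an expansion

$$
Ce^{3\xi/2}\big(1+\operatorname{Re}(\zeta e^{s_0\xi})+O(e^{-\xi/3})\big)\qquad\text{with }\zeta\ne0 .
$$

By (2.1), so do $h_0$ and $g_0$, with $\zeta$ multiplied by $(1+2s_0/3)^{-3/2}$ and $(1+2s_0/3)^{-1/2}$, respectively. If $\zeta_h$ denotes the coefficient for $h_0$, then

$$
\frac1{\mathcal U_0}=1+\frac{N_0e^\xi}{h_0}=3-\operatorname{Re}\Big(\frac{4s_0\zeta_h}{1+2s_0}e^{s_0\xi}\Big)+O(e^{-\xi/3}).
$$

It follows that $\varkappa=(g_0/h_0)(1-\mathcal U_0)=1+O(e^{-\xi/4})$, and (2.2) completes the proof. ∎

### 2.2 Nearby clusters

To a small $\eta\in X$ we associate a distribution function by setting

$$
B(\xi):=\exp\int_0^\xi\eta,\qquad E(\xi):=\int_0^\xi\frac{e^{-\eta}}{B},\qquad f(E(\xi)):=e^{-\xi}. \tag{2.4}
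$$

Thus $f$ is $C^1$ on $[0,E(\infty))$, with inverse temperature $-f_E/f=e^\eta B$. Define the scale-invariant quantities

$$
b(\xi,\sigma):=\frac{B(\sigma)}{B(\xi)},\qquad
d(\xi,\sigma):=B(\xi)\,\frac{E(\sigma)-E(\xi)}{\sigma-\xi}=\int_0^1\exp\Big(-\eta(\xi_\theta)-\int_\xi^{\xi_\theta}\eta\Big)d\theta,
$$

where $\xi_\theta:=\xi+\theta(\sigma-\xi)$.

All integrals in (1.2) will be expressed through six averages in $\sigma$. For given $\xi$, they are taken with respect to the following densities, normalised to have mass one.

| Average | Density | Interval |
|---|---|---|
| $\langle\cdot\rangle_\rho$ | $(\sigma-\xi)^{1/2}e^{-\sigma}$ | $(\xi,\infty)$ |
| $\langle\cdot\rangle_I$ | $e^{-\sigma}$ | $(\xi,\infty)$ |
| $\langle\cdot\rangle_h$ | $r_0(\sigma)^3(\xi-\sigma)^{1/2}$ | $(0,\xi)$ |
| $\langle\cdot\rangle_g$ | $r_0(\sigma)^3(\xi-\sigma)^{-1/2}$ | $(0,\xi)$ |
| $\langle\cdot\rangle_M$ | $g_0(\sigma)e^{-\sigma}$ | $(0,\xi)$ |
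| $\langle\cdot\rangle_N$ | $h_0(\sigma)e^{-\sigma}$ | $(0,\xi)$ |

At $\xi=0$ the last four are evaluation at $\sigma=0$. Functions of one variable inside an average are evaluated at $\sigma$. By the asymptotics in the proof of Lemma 2.1, each family of measures has the following property.

**(P)** The measures depend weakly continuously on $\xi\in[0,\infty)$, and $\langle e^{|\sigma-\xi|/3}\rangle$ is bounded. As $\xi\to\infty$, their densities in the variable $t=\sigma-\xi$ converge in $L^1(\mathbb R,e^{|t|/3}dt)$.

**Lemma 2.2.** *Let $\eta\mapsto V[\eta]\in X$ be smooth near $0\in X$, and let $k,l\in\mathbb R$. For each of the six averages, the map $\eta\mapsto\langle V[\eta]\,b^kd^l\rangle$ is smooth from a neighbourhood of $0$ into $X$.*

*Proof.* The function $\log b$ is linear in $\eta$, with norm at most $|\sigma-\xi|$. The derivatives of $\log d$ with respect to $\eta$ are joint cumulants of linear functionals of norm at most $1+|\sigma-\xi|$. The $m$-th derivative is therefore bounded by $C_m(1+|\sigma-\xi|)^m$. Moreover, $b^kd^l\le Ce^{C\|\eta\||\sigma-\xi|}$.

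On a small ball, every $\eta$-derivative of the integrand is thus $O(e^{|\sigma-\xi|/4})$, locally uniformly in $\eta$. By (P) and Taylor's formula, the average is a smooth map into the bounded functions.

For fixed $\eta$, the integrand is continuous in $(\xi,\sigma)$ and has a limit as $\xi\to\infty$ with $\sigma-\xi$ fixed. Hence the average lies in $X$, again by (P). ∎

**Proposition 2.3.** *For small $\eta\in X$, the distribution function (2.4) has a regular potential $\phi$ that satisfies (1.2) with $E_\infty=E(\infty)$. The maps*

$$
\eta\mapsto\mathcal A[\eta],\qquad\eta\mapsto\mathcal U[\eta],\qquad\eta\mapsto\mathcal U[\eta]'
$$

*are smooth from a neighbourhood of $0$ into $X$, with $\mathcal A[0]=0$ and $\mathcal U[0]=\mathcal U_0$.*

*Proof.* At the potential level $E(\xi)$, the density and $I$ are

$$
\rho=q_0e^{-\xi}B^{-3/2}\tilde\rho,\qquad I=e^{-\xi}B^{-1}\tilde I, \tag{2.5}
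$$

where $\tilde\rho:=\langle e^{-\eta}b^{-1}d^{1/2}\rangle_\rho$ and $\tilde I:=\langle e^{-\eta}b^{-1}\rangle_I$ depend smoothly on $\eta$ by Lemma 2.2.

To solve Poisson's equation, consider the system

$$
x'=\eta x+e^{-\eta}\Big(\frac{\tilde\rho y}{x}-1\Big),\qquad y'=y\Big(\frac{2e^{-\eta}}{x}-1-\frac\eta2\Big). \tag{2.6}
$$

It is solved by $(x_0,y_0)$ when $\eta=0$. Put $\vartheta:=1-e^{-\xi}$ and $(x,y)=\vartheta\,(z_1,z_2)$, and let a dot denote differentiation with respect to $\log(e^\xi-1)\in\mathbb R$. Then (2.6) becomes

$$
\dot z_1=-(1-\vartheta-\vartheta\eta)z_1+e^{-\eta}\Big(\frac{\tilde\rho z_2}{z_1}-1\Big),\qquad
\dot z_2=z_2\Big(\frac{2e^{-\eta}}{z_1}-1-\frac{\vartheta\eta}2\Big).
$$

The isothermal solution runs from $(2,6)$ to $(2,2)$. At these two ends, the Jacobians of the right-hand side are

$$
\begin{pmatrix}-5/2&1/2\\-3&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}-1/2&1/2\\-1&0\end{pmatrix}.
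$$

All their eigenvalues have negative real part. The forward propagator of the linearised system therefore decays exponentially, uniformly on $\mathbb R$. Integration from $-\infty$ shows that the linearised operator is an isomorphism from $\{z:z,\dot z\in X^2\}$ onto $X^2$. The implicit function theorem now gives a positive solution of (2.6) for which $(x/x_0,y/y_0)\in X^2$ depends smoothly on $\eta$.

Define $r(\xi)$ and $\phi$ by

$$
q_0r^2=ye^\xi B^{1/2},\qquad\phi(r(\xi))=E(\xi). \tag{2.7}
$$

The second equation in (2.6) gives $r'/r=e^{-\eta}/x$. Thus $r$ increases from $0$ to $\infty$, and $r^2\phi_r=xr/B$. The first equation then gives $(r^2\phi_r)_r=r^2\rho$. Since $r^2\phi_r\to0$ at the origin, $\phi$ is a regular solution of Poisson's equation.

Finally, integrating by parts as in (2.1), we find that

$$
\begin{aligned}
h&=h_0B^{-3/4}\tilde h,&\tilde h&:=\langle(y/y_0)^{3/2}e^{-\eta}b^{-1/4}d^{1/2}\rangle_h,\\
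h_E&=g_0B^{1/4}\tilde g,&\tilde g&:=\langle(y/y_0)^{3/2}e^{-\eta}b^{-1/4}d^{-1/2}\rangle_g,\\
M&=M_0B^{-3/4}\tilde M,&\tilde M&:=\langle\tilde ge^{-\eta}b^{-3/4}\rangle_M,\\
N&=N_0B^{-3/4}\tilde N,&\tilde N&:=\langle\tilde hb^{-3/4}\rangle_N,\\
D&=M_0B^{-7/4}\tilde D,\qquad&\tilde D&:=\langle\tilde I\tilde ge^{-\eta}b^{-7/4}\rangle_M .
\end{aligned} \tag{2.8}
$$

The functions with a tilde are smooth in $\eta$ by Lemma 2.2, and equal $1$ at $\eta=0$. The claim follows from

$$
\mathcal A=1-\frac{e^\eta\tilde D}{\tilde M},\qquad\mathcal U=\mathcal U_0\frac{\tilde h}{\tilde M},\qquad\mathcal U'=\mathcal U\Big(\varkappa\,\frac{e^{-\eta}\tilde g\tilde N}{\tilde h\tilde M}-1\Big). \tag{2.9}
$$

∎

## 3 A priori properties of the linearised problem

Let $A$ and $U$ be the Fréchet derivatives of $\mathcal A$ and $\mathcal U$ at $\eta=0$. The derivative of $\tilde I$ is $-2\langle\eta\rangle_I$, so (2.8) and (2.9) give

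$$
A\eta=-\eta+\Big\langle2\langle\eta\rangle_I+\int_\xi^\sigma\eta\Big\rangle_M . \tag{3.1}
$$

This formula makes sense for all bounded continuous $\eta$. For $\|\eta\|\le1$, the averaged expression is uniformly Lipschitz in $(\xi,\sigma)$. Hence $A+\mathrm{id}$ is *locally compact*, by which we mean that the image of the unit ball is equicontinuous on bounded intervals.

### 3.1 Behaviour at infinity

Let $\mathcal W$ be the convolution algebra of measures $\mu=\kappa\delta+k$, with $\kappa$ a constant and $k\in L^1(\mathbb R)$. The *symbol* of $\mu$ is $\hat\mu(s):=\int e^{-st}\,d\mu(t)$, defined at least for $s\in i\mathbb R$.

Suppose that $\kappa\ne0$ and that $\hat\mu$ has no zero on $i\mathbb R$. We use two classical results [15].

* (Wiener.) The measure $\mu$ is invertible in $\mathcal W$.
* (Krein.) The Wiener–Hopf operator $\eta\mapsto(\mu*\eta)|_{[0,\infty)}$ is Fredholm on $X_0$, and its index depends only on the winding number of $\hat\mu$.

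Here and below, functions on $[0,\infty)$ are extended by zero. We say that a bounded operator $K$ on $X$ has *tail* $K_\infty\in\mathcal W$ if

$$
\sup_{\|\eta\|\le1}|K\eta(\xi)-(K_\infty*\eta)(\xi)|\to0\qquad\text{as }\xi\to\infty .
$$

Sums and compositions of such operators have as tails the sums and convolutions of the tails.

**Lemma 3.1.** *The operators $A$, $U$ and $\eta\mapsto(U\eta)'$ have tails. Their symbols are $\hat A(s)$, $\hat U(s)$ and $s\hat U(s)$, where*

$$
\hat A(s)=\frac{(1+s)(2s-1)}{(1-s)(1+2s)},\qquad\hat U(s)=-\frac{4(1+s)\,j(s)}{3\,Q(s)},
$$

*and*

$$
j(s):=\frac{Q(s)-2(1-s)^{-3/2}(1+2s/3)^{-3/2}}{2s(1+2s)} .
$$

*On the strip $|\operatorname{Re}s|\le\frac13$, the function $j$ is holomorphic, with $|j-1|\le\frac9{10}$ and $j=1+O(|s|^{-2})$.*

*Proof.* By the proof of Proposition 2.3, the three operators are built from three kinds of operators.

* Multiplication by a function in $X$. Its tail is multiplication by the limit of that function.
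* An average of a function, or of the first variation of $\log b$ or $\log d$. It has an integrable tail by (P).
* The solution operator of the linearisation of (2.6). It has an integrable tail, because the coefficient matrix converges to a matrix with eigenvalues $s_0,\bar s_0$.

So the tails exist, and the third is the distributional derivative of the second. They are obtained by replacing all coefficients and densities by their limits. In other words, we linearise the same formulas on the whole line about $r=Ce^{\xi/2}$.

To find the symbols, take $\eta=e^{s\xi}$ with $s\in i\mathbb R\setminus\{0\}$. The limiting symbols of $\langle\cdot\rangle_I$ and $\langle\cdot\rangle_M$ are $(1-s)^{-1}$ and $(1+2s)^{-1}$. Thus (3.1) gives

$$
\hat A=-1+\frac2{(1-s)(1+2s)}-\frac2{1+2s},
$$

which is the stated expression.

Only ratios of values of $B$ and differences of values of $E$ enter the formulas. We may therefore take the variations of $\log B$ and $E$ to be $e^{s\xi}/s$ and $\varepsilon e^{s\xi}$, with $\varepsilon:=-(1+s)/s^2$. Write $[V]e^{s\xi}$ for the variation of $\log V$ at fixed $\xi$.

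From $\rho=\frac23\int_\xi^\infty e^{-\sigma}(E(\sigma)-E(\xi))^{3/2}d\sigma$ we get

$$
[\rho]=\varepsilon\big((1-s)^{-3/2}-1\big).
$$

Poisson's equation says that $\big(rE'/(\log r)'\big)'=r^3\rho\,(\log r)'$. Its linearisation is

$$
(1+2s)\big((1-2s)[r]+s\varepsilon\big)=(3+2s)[r]+[\rho],
$$

whence $[r]=\varepsilon/2-\varepsilon(1-s)^{-3/2}/Q$.

Next, $h=\frac13\int_{-\infty}^\xi(E(\xi)-E(\sigma))^{3/2}\,d(r^3)$ gives

$$
[h]=\frac{3\varepsilon}2+3\Big([r]-\frac\varepsilon2\Big)\Big(1+\frac{2s}3\Big)^{-3/2}=\frac{3\varepsilon s(1+2s)j}{Q}.
$$

Finally, $M'=e^{-\xi}h'$ gives $(1+2s)[M]=(1+2s/3)[h]$. Now $\hat U=\frac13([h]-[M])$ is the stated expression.

For the last claim, put $p:=2s(1+2s)=Q-2$. Then $(1-s)(1+2s/3)=1-p/6$, and

$$
j=1-\frac2p\big((1-p/6)^{-3/2}-1\big)=1-\frac12\int_0^1(1-\theta p/6)^{-5/2}\,d\theta .
$$

On the strip we have $\operatorname{Re}p\le\frac{10}9$, so $|j-1|\le\frac12(27/22)^{5/2}<\frac9{10}$. The first expression for $j$ gives the decay. ∎

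As $|s|\to\infty$ we have $\hat A\to-1$ and $(1+s)\hat U\to-\frac13$, and neither function vanishes on $i\mathbb R$. By Wiener's theorem, for $\eta\in L^\infty(\mathbb R)$,

$$
A_\infty*\eta=0\quad\text{or}\quad U_\infty*\eta=0\qquad\Longrightarrow\qquad\eta=0 . \tag{3.2}
$$

### 3.2 The core and the transition layer

We first treat the linear problem in the core.

**Lemma 3.2.** *If $\eta$ is bounded and continuous on $[0,\infty)$ and $A\eta=\eta(0)e^{-\xi}$, then $\eta=0$.*

*Proof.* Put $v:=\eta+\int_0^\xi\eta$ and $\bar v:=\langle v\rangle_I=2\langle\eta\rangle_I+\int_0^\xi\eta$. Then $\bar v'=\bar v-v$, and (3.1) becomes $A\eta=\langle\bar v\rangle_M-v$. Consequently,

$$
G:=e^{-\xi}\Big(M_0\bar v-\int_0^\xi\bar v\,dM_0\Big)\qquad\text{satisfies}\qquad G'=M_0e^{-\xi}A\eta=\eta(0)M_0e^{-2\xi}.
$$

The function $G$ vanishes at $0$. It also vanishes at infinity, since $M_0=O(e^{\xi/2})$ and $\bar v$ grows at most linearly. Hence $\eta(0)=0$ and $G\equiv0$.

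Differentiating $e^\xi G$ gives $\bar v'=0$. Thus $v$ is constant, equal to $v(0)=\eta(0)=0$, and so $\eta=0$. ∎

The next theorem is the central step. It concerns the region $\xi=\log(1/c)+O(1)$, and relates the incoming oscillation $\zeta$ to a heat flux $\Phi$ and a shift $\omega$ of the exponent.

**Theorem 3.3 (Transition layer).** *There are $k_1,k_2\in\mathbb C$, linearly independent over $\mathbb R$, with the following property. Suppose that a real $\eta\in L^\infty(\mathbb R)$, a number $\omega\in\mathbb R$ and a number $\zeta\in\mathbb C$ satisfy*

$$
a:=A_\infty*\eta=e^t\big(U_\infty*\eta-\omega+\operatorname{Re}(\zeta e^{s_0t})\big)\qquad\text{a.e. on }\mathbb R. \tag{3.3}
$$

*Then $\Phi:=\int_{\mathbb R}e^{-t/2}a\,dt$ converges absolutely, and*

$$
\zeta=k_1\Phi+k_2\omega . \tag{3.4}
$$

*If $\zeta=0$, then $\omega=0$ and $\eta=0$.*

*Proof.* *Step 1: a difference equation.* Put

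$$
Z(s):=\frac{\hat U(s)}{\hat A(s)}=\frac{j(s)\,(1-s)(s+\frac12)}{3\,(s-s_0)(s-\bar s_0)(\frac12-s)}.
$$

This function is holomorphic for $-\frac14<\operatorname{Re}s<\frac13$, and both $Z$ and $dZ/ds$ are $O(1/|s|)$ on closed substrips. By Plancherel's theorem and a shift of contour, $Z$ is the symbol of a function $z$ with $e^{-\gamma t}z\in L^1$ for $0\le\gamma<\frac13$. In particular, $U_\infty*\eta=z*a$.

The function $a$ is bounded, and (3.3) shows that $a=O(e^{3t/4})$ as $t\to-\infty$. Hence $\hat a(s)=\int e^{-st}a\,dt$ converges absolutely for $0<\operatorname{Re}s<\frac34$, and $\Phi=\hat a(\frac12)$. We also have $z*a=O(e^{\gamma t})$ for $0\le\gamma<\frac13$.

Using (3.3) for $t<0$, we obtain

$$
\hat a(s)=\int_0^\infty e^{-st}a\,dt+\int_{-\infty}^0e^{(1-s)t}(z*a)\,dt+\frac\omega{s-1}-\frac{\zeta/2}{s-1-s_0}-\frac{\bar\zeta/2}{s-1-\bar s_0}. \tag{3.5}
$$

This continues $\hat a$ meromorphically to the strip $\Sigma:=\{0<\operatorname{Re}s<\frac43\}$. The continuation is bounded as $|\operatorname{Im}s|\to\infty$ in closed substrips.

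Now replace $s$ by $s+1$ in (3.5), and use (3.3) in the first integral. The rational terms cancel, leaving

$$
\hat a(s+1)=Z(s)\,\hat a(s)\qquad\text{for }0<\operatorname{Re}s<\tfrac13 . \tag{3.6}
$$

*Step 2: a solution without zeros.* By Lemma 3.1, the principal logarithm of $j$ is holomorphic and $O(|s|^{-2})$ for $|\operatorname{Re}s|\le\frac13$. For $s\in\Sigma$, choose $\gamma\in(0,\frac13)$ with $\gamma<\operatorname{Re}s<\gamma+1$, and set

$$
H(s):=\frac1{2i}\int_{\gamma-i\infty}^{\gamma+i\infty}\log j(p)\,\cot\pi(p-s)\,dp .
$$

By Cauchy's theorem, $H$ does not depend on the choice of $\gamma$. It is holomorphic on $\Sigma$, bounded on closed substrips, and real on the real axis. For $0<\operatorname{Re}s<\frac13$, the contours defining $H(s+1)$ and $H(s)$ pass on opposite sides of the pole $p=s$. Hence $H(s+1)-H(s)=\log j(s)$.

It follows that

$$
Y(s):=3^{-s}e^{H(s)}\,\frac{\Gamma(s+\frac12)\,\Gamma(\frac32-s)\,\Gamma(1+s_0-s)\,\Gamma(1+\bar s_0-s)}{\Gamma(2-s)}
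$$

also satisfies (3.6). In $\Sigma$, this function has no zeros and is real on the real axis. Its only poles there are simple ones at $1+s_0$ and $1+\bar s_0$. By Stirling's formula,

$$
|Y(s)|^{-1}\le C(1+|s|)^Ce^{3\pi|\operatorname{Im}s|/2}
$$

on closed substrips.

*Step 3: the quotient.* The function $\hat a/Y$ extends to a $1$-periodic meromorphic function on $\mathbb C$, with at most simple poles at the integers and no other poles. After subtracting a multiple of $\cot\pi s$, we obtain a periodic entire function that is $o(e^{2\pi|\operatorname{Im}s|})$. All its nonconstant Fourier modes vanish. Therefore

$$
\hat a(s)=Y(s)\Big(\frac\Phi{Y(\frac12)}+\frac{\pi\omega}{Y(1)}\cot\pi s\Big), \tag{3.7}
$$

where the coefficients are read off from the value at $s=\frac12$ and the residue at $s=1$.

Comparing the residues of (3.5) and (3.7) at $1+s_0$ gives (3.4), with

$$
k_1=-\frac{2\operatorname{Res}_{1+s_0}Y}{Y(\frac12)}\ne0\qquad\text{and}\qquad\frac{k_2}{k_1}=\frac{\pi Y(\frac12)}{Y(1)}\cot\pi s_0 .
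$$

Since $s_0$ is not real, neither is $\cot\pi s_0$. So $k_1$ and $k_2$ are linearly independent over $\mathbb R$.

If $\zeta=0$, then $\Phi=\omega=0$. Hence $a=0$ by (3.7), and $\eta=0$ by (3.2). ∎

## 4 Construction of the collapse profiles

We now add a source to (1.6) and consider

$$
\mathcal A[\eta]=ce^\xi\big(\mathcal U[\eta]-\nu\big)+\lambda e^{-\xi},\qquad\nu:=\mathcal U[\eta](\infty),\qquad\lambda:=\eta(0). \tag{4.1}
$$

The value $\eta(0)$ is free to serve as the strength of the source, because adding a multiple of $e^{-\xi}$ to $\eta$ only changes the unit of energy. With

$$
a[\eta]:=\mathcal A[\eta]-\eta(0)e^{-\xi}\qquad\text{and}\qquad w[\eta]:=\mathcal U[\eta]-\mathcal U[\eta](\infty),
$$

equation (4.1) becomes $a=ce^\xi w$.

To remove the unbounded coefficient, define for $g\in X$

$$
R_cg(\xi):=\frac13\int_\xi^\infty\exp\Big(-(\sigma-\xi)-\frac c3(e^\sigma-e^\xi)\Big)g(\sigma)\,d\sigma,\qquad S_cg:=ce^\xi R_cg .
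$$

Then $(ce^\xi+3-3\partial_\xi)R_cg=g$, which shows that $S_c$ is locally compact. The kernel of $S_c$ is positive and supported in $\sigma\ge\xi$. Its mass is at most $\min\{1,ce^\xi\}$, and its mass beyond $\xi+T$ is at most $e^{-T}$.

As $\xi\to\infty$, the mass tends to $1$ and concentrates at $\sigma=\xi$, locally uniformly in $c>0$. Hence $S_c$ maps $X$ to itself and preserves the limit at infinity. For each $g\in X$, the map $c\mapsto S_cg\in X$ is continuous on $c>0$.

We seek zeros of

$$
F_c(\eta):=a[\eta]-S_c\big(a[\eta]+3w[\eta]-3w[\eta]'\big)\in X_0 .
$$

By Proposition 2.3, $F_c$ is smooth on a ball that does not depend on $c$, and its second derivative is bounded there uniformly in $c$.

Setting $V:=R_c(a+3w-3w')$, we have

$$
F_c=a-ce^\xi V=3(1-\partial_\xi)(V-w).
$$

Since $V-w$ is bounded, this gives $\|V-w\|\le\frac13\|F_c\|$. Therefore

$$
|a-ce^\xi w|\le(1+ce^\xi)\,\|F_c(\eta)\| . \tag{4.2}
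$$

In particular, every zero of $F_c$ solves (4.1).

The derivative of $F_c$ at $0$ is $L_c=a_1-S_cP$, where

$$
a_1\eta:=A\eta-\eta(0)e^{-\xi},\qquad w_1\eta:=U\eta-(U\eta)(\infty),\qquad P:=a_1+3(1-\partial_\xi)w_1 .
$$

The argument that gave (4.2) also gives

$$
|a_1\eta-ce^\xi w_1\eta|\le(1+ce^\xi)\,\|L_c\eta\| . \tag{4.3}
$$

The operator $\eta\mapsto P\eta+3(U\eta)(\infty)$ has a tail $P_\infty$ with symbol $\hat A+3(1-s)\hat U$. This symbol vanishes at infinity, so $P_\infty\in L^1(\mathbb R)$. This cancellation is the reason for the factor $3$ in the definition of $F_c$.

**Proposition 4.1 (Uniform invertibility).** *For all small $c>0$, the operator $L_c\colon X\to X_0$ is an isomorphism, and $\|L_c^{-1}\|$ is bounded independently of $c$.*

*Proof.* *Step 1: the index is zero.* Fix $c>0$ and restrict $L_c$ to $X_0$, where $(U\eta)(\infty)=0$. The functions $P_\infty*\eta$ with $\|\eta\|\le1$ are uniformly equicontinuous, so $S_cP$ also has tail $P_\infty$.

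Thus $L_c+\mathrm{id}$ is locally compact and has an integrable tail. By the Arzelà–Ascoli theorem, $L_c|_{X_0}$ is a compact perturbation of the Wiener–Hopf operator with symbol

$$
-3(1-s)\hat U(s)=\frac{1-s}{1+s}\cdot\frac{4(1+s)^2j(s)}{Q(s)} .
$$

The second factor has winding number zero, because $\operatorname{Re}j>0$ and both zeros of $Q$ lie in the left half-plane. The first factor is the symbol of

$$
\eta\mapsto2\int_0^\xi e^{\sigma-\xi}\eta(\sigma)\,d\sigma-\eta .
$$

This operator is injective on $X_0$, with range $\{g\in X_0:\int_0^\infty e^{-\xi}g\,d\xi=0\}$. By Krein's theorem, $L_c|_{X_0}$ has index $-1$. Since $X_0$ has codimension one in $X$, the operator $L_c\colon X\to X_0$ has index zero.

It remains to prove that $\|\eta\|\le C\|L_c\eta\|$ for small $c$. We use the method of limit operators [19]. Suppose to the contrary that

$$
c_n\to0,\qquad\|\eta_n\|=1,\qquad\|L_{c_n}\eta_n\|\to0 .
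$$

Put $\ell_n:=\log(1/c_n)$, and choose $\xi_n$ with $|\eta_n(\xi_n)|\ge\frac12$. We pass to subsequences without further comment, and assume that $(U\eta_n)(\infty)\to\omega$.

*Step 2: the transition layer.* By (4.3) and Lemma 3.1, every weak-$*$ limit of $\eta_n(\ell_n+\cdot)$ in $L^\infty(\mathbb R)$ solves (3.3) with $\zeta=0$. Theorem 3.3 shows that $\omega=0$ and that $\eta_n(\ell_n+\cdot)\to0$ weak-$*$.

*Step 3: the case $\xi_n\to\infty$.* Let $\eta$ be a weak-$*$ limit of $\eta_n(\xi_n+\cdot)$. There are three possibilities.

* If $\xi_n-\ell_n$ converges, then $\eta=0$ by Step 2.
* If $\xi_n-\ell_n\to-\infty$, then (4.3) gives $A_\infty*\eta=0$.
* If $\xi_n-\ell_n\to+\infty$, then dividing (4.3) by $c_ne^\xi$ gives $U_\infty*\eta=\omega=0$.

By (3.2), $\eta=0$ in every case. Recall that $P_\infty$ and the tail of $a_1+\mathrm{id}$ are integrable, and that $\omega=0$. Hence $(a_1+\mathrm{id})\eta_n$ and $P\eta_n$, translated by $\xi_n$, tend to zero locally uniformly.

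The bounds on the kernel of $S_c$ then give $S_{c_n}P\eta_n(\xi_n)\to0$. Since

$$
\eta_n=(a_1+\mathrm{id})\eta_n-S_{c_n}P\eta_n-L_{c_n}\eta_n, \tag{4.4}
$$

we conclude that $\eta_n(\xi_n)\to0$, a contradiction.

*Step 4: the case of bounded $\xi_n$.* The last two terms in (4.4) tend to zero locally uniformly on $[0,\infty)$, and $a_1+\mathrm{id}$ is locally compact. Thus $\eta_n$ converges locally uniformly to a bounded continuous function $\eta\ne0$. By (3.1) and dominated convergence, $A\eta=\eta(0)e^{-\xi}$. This contradicts Lemma 3.2. ∎

**Theorem 4.2 (Curve of heated profiles).** *There are $c_*>0$ and a continuous curve $(0,c_*)\ni c\mapsto\eta_c\in X$ of solutions of (4.1), with $\|\eta_c\|\le Cc^{1/4}$.*

*Proof.* We have $a[0]=0$ and $w[0]=\mathcal U_0-\frac13$. By (2.3),

$$
|F_c(0)(\xi)|\le C\min\{1,ce^\xi\}\,e^{-\xi/4}\le Cc^{1/4}.
$$

By Proposition 4.1, the map $\eta\mapsto\eta-L_c^{-1}F_c(\eta)$ has Lipschitz constant at most $\frac12$ on a closed ball that does not depend on $c$. For small $c$ it maps this ball into itself. Its fixed point satisfies $\|\eta_c\|\le2\|L_c^{-1}F_c(0)\|\le Cc^{1/4}$.

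Continuity follows from

$$
\|\eta_c-\eta_{\bar c}\|\le2\|L_c^{-1}F_c(\eta_{\bar c})\|\le C\|F_c(\eta_{\bar c})-F_{\bar c}(\eta_{\bar c})\|,
$$

because the right-hand side tends to zero as $c\to\bar c$. ∎

The strength of the source is determined by conservation of energy. The definitions (1.2) give

$$
\partial_E(Df-MI)=Df_E+Mf=Mf\mathcal A .
$$

Moreover, $Df-MI=M_0e^{-\xi}B^{-7/4}(\tilde D-\tilde M\tilde I)$ vanishes at $\xi=0$ and, for small $\eta$, at $\xi=\infty$. Introduce the positive weight

$$
m:=MfE'=M_0e^{-\xi}B^{-7/4}\tilde Me^{-\eta}.
$$

Then $\int_0^\infty m\mathcal A\,d\xi=0$, that is,

$$
\lambda\int_0^\infty me^{-\xi}\,d\xi=-\int_0^\infty m\,a[\eta]\,d\xi . \tag{4.5}
$$

Along the curve of Theorem 4.2, write $c=e^{-\ell}$ and define

$$
\Phi(\ell):=\frac{c^{-1/4}}{m(\ell)}\int_0^\infty m\,a[\eta_c]\,d\xi,\qquad\omega(\ell):=c^{-1/4}\big(\mathcal U[\eta_c](\infty)-\tfrac13\big).
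$$

Both functions are continuous for large $\ell$, and $\omega$ is bounded. By (4.5), the source vanishes exactly when $\Phi(\ell)=0$.

**Proposition 4.3.** *As $\ell\to\infty$,*

$$
k_1\Phi(\ell)+k_2\omega(\ell)=\zeta_0e^{i\sqrt7\ell/4}+o(1).
$$

*Proof.* Any sequence $\ell\to\infty$ has a subsequence along which

$$
\omega(\ell)\to\omega,\qquad\zeta_0e^{i\sqrt7\ell/4}\to\zeta,\qquad c^{-1/4}\eta_c(\ell+\cdot)\to\eta\quad\text{weak-}*\text{ in }L^\infty(\mathbb R).
$$

It suffices to prove the claim along such subsequences.

Put $a_\ell(t):=c^{-1/4}a[\eta_c](\ell+t)$. Since $a[\eta_c]=a_1\eta_c+O(c^{1/2})$ in $X$, the functions $a_\ell$ are uniformly bounded and converge weak-$*$ to $A_\infty*\eta$.

On the other hand, $a[\eta_c]=ce^\xi w[\eta_c]$ and $\mathcal U[\eta_c]=\mathcal U_0+U\eta_c+O(c^{1/2})$. By (2.3) and Lemma 3.1, for every $t$,

$$
a_\ell(t)\to e^t\big((U_\infty*\eta)(t)-\omega+\operatorname{Re}(\zeta e^{s_0t})\big),
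$$

and $|a_\ell(t)|\le C\min\{1,e^{3t/4}\}$. The two limits agree, so (3.3) holds.

Finally, $m(\ell+t)/m(\ell)$ converges to $e^{-t/2}$, and for large $\ell$ it is bounded by $Ce^{-t/2+|t|/8}$. Dominated convergence gives

$$
\Phi(\ell)\to\int_{\mathbb R}e^{-t/2}(A_\infty*\eta)\,dt,
$$

and the claim follows from (3.4). ∎

*Proof of Theorem 1.1.* *The eigenvalues.* Let $K:=|\zeta_0/k_2|>0$, and choose $\ell_*$ such that $\zeta_0e^{i\sqrt7\ell_*/4}=-Kk_2$. Proposition 4.3 becomes

$$
\frac{k_1}{k_2}\Phi(\ell)+\omega(\ell)=-Ke^{i\sqrt7(\ell-\ell_*)/4}+o(1).
$$

Take imaginary parts, and recall that $\operatorname{Im}(k_1/k_2)\ne0$. By the intermediate value theorem, $\Phi$ has zeros

$$
\ell_n=\ell_*+\frac{4\pi n}{\sqrt7}+o(1)
$$

for all large $n$. Taking real parts gives $\omega(\ell_n)=-(-1)^nK+o(1)$.

At $c_n:=e^{-\ell_n}$ the source $\eta_{c_n}(0)$ vanishes. We thus obtain a solution of (1.2), (1.5) with $f(0)=-f_E(0)=1$ and

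$$
\nu_n-\tfrac13\sim-(-1)^nKc_n^{1/4}.
$$

Define $\alpha_n$ from $\nu_n$ by (1.4). Since $d\nu/d\alpha=-\frac16$ at $\alpha=2$, the stated asymptotics hold with $C_1=e^{-\ell_*}$ and $C_2=6Ke^{-\ell_*/4}$. We now fix $n$ and drop it from the notation.

*The halo.* By (1.6), $\mathcal U-\nu=O(e^{-\xi})$. Since $h'/h$ is bounded at infinity, the function

$$
(\log M-\nu\log h)'=(\mathcal U-\nu)\,h'/h
$$

is integrable there, and so $M\sim Ch^\nu$. As $he^{-\xi}/M\to\nu$, we get $h^{1-\nu}\sim Ce^\xi$. The first line of (2.8) now gives

$$
B\sim Ce^{\kappa\xi},\qquad\text{where}\qquad(1-\nu)\Big(\frac32-\frac{3\kappa}4\Big)=1 .
$$

By (1.4), this means $\kappa=(2\alpha-4)/(6-\alpha)$. From (2.5) and (2.7),

$$
r^2\sim Ce^{(1+\kappa/2)\xi}\qquad\text{and}\qquad\rho\sim Ce^{-(1+3\kappa/2)\xi}.
$$

Since $(4+6\kappa)/(2+\kappa)=\alpha$, we conclude that $\rho\sim Cr^{-\alpha}$.

If $\alpha>2$, then $\kappa>0$, and (2.4) gives $E_\infty-E\sim Cf^\kappa$. If $\alpha<2$, then $E_\infty=\infty$. This proves Remark 1.2. The statements about the time-dependent solution follow from $\rho(t,r)=R^{-\alpha}\rho(r/R)$.

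*Smoothness.* Suppose that $f\in C^k([0,E_\infty))$, which is known for $k=1$. Then $\rho$ is a $C^k$ function of $\phi$. The identity

$$
\frac{d\phi}{d(r^2)}=\frac12\int_0^1\rho(\theta r)\,\theta^2\,d\theta>0
$$

shows that $\phi$ is a $C^{k+1}$ function of $r^2$. Its inverse has the form $r^2=\phi\,\psi(\phi)$, with $\psi\in C^k$ positive. As in (2.1), we find that

$$
h=\frac{E^3}2\int_0^1\big(\theta\psi(\theta E)\big)^{3/2}(1-\theta)^{1/2}d\theta,\qquad
h_E=\frac{E^2}4\int_0^1\big(\theta\psi(\theta E)\big)^{3/2}(1-\theta)^{-1/2}d\theta .
$$

Thus $h/E^3$, $M/E^3$ and $D/E^3$ are positive $C^k$ functions on $[0,E_\infty)$. Equation (1.5) then gives $f_E\in C^k$. By induction, $f$ and $\phi$ are smooth. ∎

## 5 Conclusion

We have shown that the orbit-averaged Fokker–Planck equation admits self-similar core collapse, and that it does so with infinitely many exponents. The profiles are the points at which an artificial heat source vanishes along a curve of solutions issuing from the isothermal sphere. Every second profile has its exponent in the classical range $2<\alpha<\frac52$, while the others have $\alpha<2$.

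Two questions remain. The first is whether the curve in Theorem 4.2 can be continued to the computed profile with $\alpha\approx2.23$. The second is how many unstable directions each profile has, which would help explain why simulations select a single exponent.
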